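\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand\R{\mathbb R}
\newcommand\Prob{\mathbb P}
\newcommand\E{\mathbb E}
\newcommand\LL{\mathcal L}
\newcommand\NN{\mathcal N}
\newcommand\TT{\mathcal T}
\newcommand\XX{\mathcal X}
\newcommand\eps{\epsilon}
\DeclareMathOperator\osc{osc}
\numberwithin{equation}{section}

\begin{document}
\title{Pattern Rigidity in Conformal Dimension Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a one-ended hyperbolic group whose boundary has Ahlfors regular conformal dimension at most two. Let $\LL$ be a symmetric pattern of limit sets, possibly empty, that has no cut pair. We show that either the pattern-preserving quasi-isometries have uniformly bounded constants, or $\partial G$ is the $2$-sphere. The key step is an analytic characterization of the $2$-sphere among group boundaries. We deduce that every one-ended hyperbolic one-relator or free-by-cyclic group is quasi-isometrically rigid, unless it splits over a two-ended subgroup or is virtually a surface group.
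\end{abstract}

\maketitle
\tableofcontents

\section{Preliminaries}

\subsection{Statement of Results}
Throughout, $G$ is a one-ended hyperbolic group. A \emph{symmetric pattern} $\LL$ consists of the translates of the limit sets of finitely many infinite quasiconvex subgroups of infinite index. We allow $\LL=\emptyset$. Following Mj \cite{mj}, let $PPQI(G,\LL)$ be the group of boundary values of quasi-isometries that permute $\LL$. For $\LL=\emptyset$ it is $QI(G)$. The group is \emph{uniform} if all its elements are boundary values of $(K,\eps)$-quasi-isometries for a single pair $(K,\eps)$.

\begin{question}\label{qn}
For which pairs $(G,\LL)$ is $PPQI(G,\LL)$ uniform?
\end{question}

Mj divided the pattern rigidity problem of Schwartz \cite{sch} and Mosher--Sageev--Whyte \cite{msw} into two parts. One is of Hilbert--Smith type. The other is local compactness of $PPQI(G,\LL)$, which is what uniformity provides. He proved uniformity for filling codimension one subgroups and left the general case open \cite[Section 6.3]{mj}. For patterns of lines, Cashen and Martin ask a closely related question \cite[Question 1]{cm}.

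Other positive answers come from special geometry. They include patterns in real hyperbolic space \cite{sch,bi}, line patterns in free groups \cite{cmac}, Fuchsian buildings \cite{bp1,xie}, round carpets \cite{bkm}, and the topologically rigid groups of \cite{kk}. We give an answer that depends only on the Ahlfors regular conformal dimension $ACD(\partial G)$. This is the infimum of the dimensions of Ahlfors regular metrics quasi-symmetric to a visual metric. It need not be attained.

A \emph{cut pair of $\LL$} is a pair $\{a,b\}$ whose complement in $\partial G$ is partitioned into two non-empty open sets, in such a way that every $L\in\LL$ missing $a$ and $b$ lies in one of them.

\smallskip
\noindent{\bf Theorem \ref{main}.} \emph{Suppose that $ACD(\partial G)\le2$ and that $\LL$ has no cut pair. Then $PPQI(G,\LL)$ is uniform, or $\partial G$ is homeomorphic to $S^2$.}
\smallskip

Cut pairs must be excluded because of Dehn twists, and the sphere because of lattices in $PSL_2(\mathbb C)$. The main difficulty is dimension exactly two. There these flexible lattices have to be told apart from all other groups, and this is also the case required for the following application.

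\smallskip
\noindent{\bf Theorem \ref{onerel}.} \emph{Let $G$ be a one-relator group, or the mapping torus of an injective endomorphism of a finitely generated free group. Suppose that $G$ is hyperbolic and one-ended, does not split over a two-ended subgroup, and is not virtually a surface group. Then $QI(G)$ is uniform. All finitely generated groups quasi-isometric to $G$ act properly and cocompactly on one connected locally finite graph.}
\smallskip

The proof has four ingredients.\\
1) We measure functions on $\partial G$ by sums of oscillations, as in the $\ell^p$-cohomology of Bourdon--Pajot and Bourdon--Kleiner \cite{bp2,bk2}. We blow them up at random places, in the spirit of Benjamini--Schramm \cite{bs}.\\
2) We compare these sums with a quantity that pattern-preserving homeomorphisms leave exactly unchanged. It is a relative of Schramm's transboundary extremal length \cite{schramm} and of total persistence \cite{cehm}. If uniformity fails, the comparison produces a function of finite energy whose level sets have no compact piece.\\
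3) Such a function exists only when $\partial G\cong S^2$ (Theorem \ref{sphere}). The proof uses a Loewner-type estimate (cf.\ \cite{hk}) and a pair of functions as coordinates (cf.\ Rajala \cite{raj}).\\
4) To verify the dimension hypothesis in Theorem \ref{onerel}, we use the vanishing of the second $\ell^2$-Betti number (Section \ref{betti}). Relations between conformal dimension and $\ell^p$-cohomology go back to Pansu and Gromov; see \cite{gro,bk2}.

We do not settle Question \ref{qn} in conformal dimension greater than two. In particular, we do not settle it for negatively curved manifolds of dimension at least four.

\smallskip
\noindent{\bf Notation.} $Z=\partial G$ carries a visual metric $d$ of diameter one. The letters $C,c$ denote positive constants that may change from line to line. We write $N_\eta(A)$ for the $\eta$-neighborhood of $A$, and $p'=p/(p-1)$.

\subsection{Boundaries}
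The space $Z$ is a doubling, locally connected continuum without cut points \cite{bm,bow,swa}. By compactness this gives:

\smallskip
\noindent{\bf (S)} For each $\eps>0$ there is $\delta>0$ such that, if $Y\subset Z$ has diameter less than $\delta$, then one component of $Z\setminus Y$ has complement of diameter less than $\eps$.
\smallskip

There is $\lambda$ such that any two points $y,y'$ are joined by an arc of diameter at most $\lambda d(y,y')$, and each ball $B$ lies in a continuum inside $\lambda B$ \cite{bonk}. We use standard facts on continua freely \cite{why}. One is boundary bumping: each component of a proper closed subset of a continuum meets the frontier of that subset.

Changing the base point of a visual metric gives the following, with uniform constants. For each $z\in Z$ and $r\in(0,1]$ there is $g\in G$ with
\begin{equation}\label{elev}
d(gy,gy')\asymp\frac{r\,d(y,y')}{(r+d(y,z))(r+d(y',z))}\qquad(y,y'\in Z).
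\end{equation}
Conversely, each $g\in G$ satisfies \eqref{elev} for some $z,r$.

For $k\ge0$ let $V_k\subset Z$ be maximal with mutual distances greater than $2^{-k}$, and let $V=\bigsqcup V_k$. For $x\in V_k$ put $|x|=k$ and $r_x=2^{-k}$, and let $B_x$ be the open ball $B(x,2r_x)$. Every set of diameter less than $2^{-k}$ lies in some $B_x$ with $|x|=k$. Give each point of $V_{k+1}$ a parent in $V_k$ within distance $2^{-k}$. Then $V$ is a rooted tree, and the ball of a vertex lies in the ball of its parent.

Let $g_x$ satisfy \eqref{elev} for $(x,r_x)$. Put $\xi_x=g_x\zeta$, where $d(\zeta,x)\ge1/2$. From \eqref{elev} we read off:

\smallskip
\noindent{\bf (E1)} $d(g_xx,\xi_x)\ge c$, and $g_x^{-1}(Z\setminus B(\xi_x,\eta))\subset B(x,Cr_x/\eta)$.\\
{\bf (E2)} On $B(x,Rr_x)$, the map $g_x$ multiplies distances by $1/r_x$, up to a factor depending on $R$.\\
{\bf (E3)} If a set of diameter at least $\delta$ meets $B(x,Rr_x)$, its image under $g_x$ has diameter at least $c(\delta,R)$.

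\subsection{Patterns}
Only finitely many members of $\LL$ have diameter above a given positive bound \cite[Section 1.3]{mj}. By (E2), each $B_x$ therefore contains boundedly many members of diameter comparable to $r_x$.

\begin{lemma}\label{degen}
If $P=PPQI(G,\LL)$ is not uniform, there are disjoint continua $E_0,E_1\subset Z$ and $f_n\in P$ such that the diameters of $f_nE_0$ and $f_nE_1$ are bounded below, while $d(f_nE_0,f_nE_1)\to0$.
\end{lemma}

\begin{proof}
Let $\NN_\delta=\NN_\delta^{-1}$ consist of those $f\in P$ that take some $\delta$-separated triple to a $\delta$-separated triple. Suppose first that every $\NN_\delta$ is equicontinuous, and so relatively compact in $Homeo(Z)$. The action of $G$ on triples is proper and cocompact. Hence, for a fixed $\NN=\NN_\delta$, we can choose $\Phi_f(g)\in G$ with $\Phi_f(g)^{-1}fg\in\NN$ for all $f\in P$, $g\in G$. For a generator $s$,
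\[
\Phi_f(g)^{-1}\Phi_f(gs)\in\NN s\NN,\qquad g^{-1}\Phi_{f^{-1}}\Phi_f(g)\in\NN\NN .
\]
These sets contain finitely many elements of $G$, so the $\Phi_f$ are uniform quasi-isometries. If $g_n\to z\in Z$, the convergence property gives $\Phi_f(g_n)\to fz$. So $P$ is uniform, contrary to hypothesis.

Thus there are $\delta$, maps $f_n\in\NN_\delta$, and points $a_n\to a$, $b_n\to b\ne a$, such that $f_na_n$ and $f_nb_n$ have a common limit $\zeta$. We may assume that the defining triples and their images converge. Two of their points, with limits $\tau_1\ne\tau_2$, have images staying away from $\zeta$. Since $Z$ has no cut point, two disjoint, possibly degenerate, arcs join $\{a,b\}$ to $\{\tau_1,\tau_2\}$ \cite{why2}. Take for $E_0,E_1$ disjoint continua that are neighborhoods of these arcs.
\end{proof}

\section{Oscillation Sums}

\subsection{Energy}
For a continuous real function $u$ put
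\[
\omega_u(x)=\osc(u,B_x),\qquad e_j(u;A)=\sum_{y\in V_j,\ B_y\cap A\ne\emptyset}\omega_u(y)^2,\qquad e_j(u)=e_j(u;Z).
\]
Doubling and linear connectivity give
\begin{equation}\label{adj}
e_{j+1}(u;A)\le Ce_j(u;A),\qquad e_j(u)\le Ce_{j+1}(u).
\end{equation}
If $\omega_u(x)>0$, the \emph{blow-up} of $u$ at $x$ is $u_x=(u\circ g_x^{-1}-u(x))/\omega_u(x)$.

Let $F\subset Z$ be finite. A continuous function $w$ on $Z\setminus F$ has \emph{finite energy} if
\[
\liminf_{J\to\infty}\frac1J\sum_{j\le J}e_j(w;A)<\infty\quad\text{for each compact }A\subset Z\setminus F.
\]
In such sums we omit the finitely many initial levels whose balls can reach from $A$ to $F$.

\begin{lemma}\label{change}
Let $h\in G$.\\
a) Suppose $h$ multiplies distances on $N_\eta(A)$ by $2^{-k}$ up to a factor $\Lambda$, where $k\ge0$. Then $e_j(u\circ h;A)\le Ce_{j+k-l}(u;hA)$ for $j\ge j_0$. Here $C$ and $l\le j_0$ depend only on $\Lambda,\eta$.\\
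b) For continuous $u:Z\to[0,1]$ we have $\sum_{j\le J}e_j(u\circ h)\le C\sum_{j\le J+l_h}e_j(u)+C_h$, with $C$ independent of $h$.
\end{lemma}

\begin{proof}
Each small ball $B_y$ is mapped into some $B_{y'}$ of the rescaled size, and $y\mapsto y'$ is boundedly many to one. For (b), note that by \eqref{elev} each $h$ is a similarity on sufficiently small sets, up to a factor independent of $h$.
\end{proof}

If $p>ACD(Z)$, choose a metric $d'$ quasi-symmetric to $d$ and Ahlfors regular of dimension $s<p$. For fixed $R$, the $s$-th powers of the $d'$-diameters of the sets $RB_x$, $x\in V_k$, have bounded sum. These diameters decay exponentially in $k$. So there is $\alpha>0$ such that every $d'$-Lipschitz function $u$ satisfies
\begin{equation}\label{lip}
\sum_{x\in V_k}\osc(u,RB_x)^p\le C_{u,R}\,e^{-\alpha k}.
\end{equation}

\subsection{Blow-ups}
\begin{prop}\label{select}
Let $u_n$ be continuous on $Z$, let $p_n\in[2,3]$ tend to $2$, and let $a_n:\mathbb N\to[0,1]$ be non-increasing. Suppose the weights $a_n(|x|)\omega_{u_n}(x)^{p_n}$ have finite positive sum, and let $\Prob_n$ be the probability on $V$ proportional to them. Assume that
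\begin{equation}\label{slow}
\Prob_n\{x:a_n(|x|+j)<a_n(|x|)/2\}\to0\quad\text{for each }j,
\end{equation}
and let $\XX_n\subset V$ satisfy $\Prob_n(\XX_n)\to0$. Then along a subsequence there are $x_n\notin\XX_n$ and a finite set $F$ such that $\xi_{x_n}\to\xi\in F$ and the blow-ups $w_n=(u_n)_{x_n}$ converge, locally uniformly on $Z\setminus F$, to a function of finite energy.
\end{prop}

\begin{proof}
Let $x_n$ have law $\Prob_n$. The data $(\xi_{x_n},(\omega_{w_n}(y))_{y\in V})$ lie in the compact space $Z\times[0,\infty]^V$. Pass to a subsequence and use Skorokhod's representation theorem. We may then assume that almost surely the data converge to some $(\xi,\omega_\infty)$, and that $x_n\notin\XX_n$ for large $n$.

By (E1), (E2) and Lemma \ref{change}, for $j\ge j_\eta$ and $p\in[2,3]$,
\[
\omega_u(x)^p\sum_{y\in V_j,\ d(y,\xi_x)>\eta}\omega_{u_x}(y)^p\le C_\eta\sum_{y'\in V_{|x|+j-l},\ d(y',x)\le C_\eta r_x}\omega_u(y')^p .
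\]
(The proof of that lemma works for any exponent.) Each $y'$ occurs for boundedly many $x$. Sum over $x$ with weights $a_n(|x|)$, and use \eqref{slow} and Fatou's lemma. This gives
\begin{equation}\label{fatou}
\E\sum_{y\in V_j,\ d(y,\xi)>\eta}\omega_\infty(y)^2\le C_\eta\qquad(j\ge j_\eta).
\end{equation}

Call $z\ne\xi$ a \emph{jump} if $\inf\{\omega_\infty(y):z\in B_y\}>0$. We claim that almost surely there are at most $N$ jumps, where $N$ bounds the number of $y\in V_k$ with $B_y$ meeting a given ball of radius $2^{-k}$.

A vertex of a finite rooted tree $\TT$ is a \emph{$T$-fork} if two of its children start descending paths of $T$ vertices. There are at most $|\TT|/T$ such forks. Indeed, the vertices starting such paths form a subtree. It has more leaves than branch points, and the paths from its leaves are disjoint. We apply this to
\[
\TT_n(s,t)=\{y:a_n(|y|)>s,\ \omega_{u_n}(y)>t\}.
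\]
Call $x$ \emph{$(b,T)$-bad} if $B(x,2^br_x)$ contains $N+1$ points that are $2^{-b}r_x$-separated, each lying in a ball $B_y$ with $|y|=|x|+b+3+T$ and $\omega_{u_n}(y)\ge2^{-b}\omega_{u_n}(x)$. If there are $N+1$ jumps, then for some $b$ and every $T$, the vertex $x_n$ is $(b,T)$-bad for all large $n$.

For bad $x$, the vertices $y$ have distinct ancestors at level $|x|+b+3$, while two share an ancestor at level $\max(|x|-b,0)$. Suppose also that $x\in\TT_n(s,t)$ and $a_n(|x|+b+3+T)\ge a_n(|x|)/2$. Then $\TT_n(s/2,2^{-b}t)$ has a $T$-fork whose position and size agree with those of $x$ up to constants depending on $b$. So there are at most $C_b|\TT_n(s/2,2^{-b}t)|/T$ such $x$. Integrating against $p_nt^{p_n-1}\,ds\,dt$ shows that $\limsup_n\Prob_n(\text{bad})\le C_b/T$. Letting $T\to\infty$ proves the claim.

Fix a typical sample, and let $F$ consist of $\xi$ and the jumps. By \eqref{fatou}, the oscillation of $w_n$ is locally bounded on the connected set $Z\setminus\{\xi\}$. By (E1), $w_n$ vanishes at a point staying away from $\xi$. So the $w_n$ are locally bounded there. They are equicontinuous at each point outside $F$, so a subsequence converges. The limit has finite energy, by Fatou's lemma applied to the Ces\`aro means in \eqref{fatou}.
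\end{proof}

\section{Functions with Large Level Sets}
No assumption on conformal dimension is made in this section.

\subsection{A Second Coordinate}
\begin{lemma}\label{cross}
Let $F$ be finite, and let continuous functions $v_n$ converge locally uniformly on $Z\setminus F$ to $w$. Suppose $w$ has finite energy and is not locally constant. Suppose that for each compact $A\subset Z\setminus F$ there is $c>0$ such that, for large $n$, each point of $A$ lies in a continuum of diameter at least $c$ on which $v_n$ is constant. Then there are $g\in G$ and a compact $A\subset Z\setminus(F\cup g^{-1}F)$ with
\[
\liminf_n\ \mathrm{Area}\big((v_n,v_n\circ g)(A)\big)>0.
\]
\end{lemma}

\begin{proof}
By boundary bumping and Hausdorff limits, $w$ has level continua of the same kind. An infinite point stabilizer in $G$ is two-ended and fixes a second point. Let $F^+$ be $F$ together with these second points for the stabilizers of points of $F$. Choose an arc $E\subset Z\setminus F^+$ on which $w$ is not constant, and a compact neighborhood $A_0$ of $E$ missing $F^+$.

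\emph{Step 1: regular vertices.} Consider $x\in V$ lying in $A_0$, with $|x|$ large and $\omega_w(x)>0$. On $g_x(\lambda B_x)$ the function $w_x$ takes every value in an interval $J_x\subset[-1,1]$ of length $1/2$. Each such value is taken on a continuum of diameter at least $c$ in $A_x=g_x(2\lambda B_x)$.

Fix a large $j$. Let $Y_x$ be the set of $y\in V_j$ such that $B_y$ meets $A_x$, $\omega_{w_x}(y)\le1/100$ and $|w_x(y)|\le2$. Call $x$ \emph{regular} if $w_x$ takes each value in $J_x$ within distance $2^{-j}$ of $Y_x$. If $x$ is not regular, some level continuum is covered by balls of oscillation above $1/100$, so $e_j(w_x;A_x)\ge c2^j$. By Lemma \ref{change},
\[
e_{|x|+j-l}(w;2\lambda B_x)\ge c2^j\omega_w(x)^2,
\]
with $c,l$ independent of $j$. Suppose only finitely many $x$ are regular. Summing over $x\in V_k$ gives
\[
e_{k+j-l}(w;N_{C2^{-k}}(A))\ge2e_k(w;A)
\]
for all large $k$ and all $A$ in a fixed small neighborhood of $E$. Iterate this from $A=E$, in each residue class of $k$ modulo $j-l$. We get $e_k(w;A_0)\to\infty$, contrary to finite energy.

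So there are regular $x_i$ with $|x_i|\to\infty$. Write $g_i=g_{x_i}$ and $w_i=w_{x_i}$. We may assume that the sets $Y_{x_i}$ all equal $Y$, that the $w_i$ agree on $Y$ to within $1/100$, and that $x_i\to z^*$ and $\xi_{x_i}\to\xi^*$. Then $g_i\to\xi^*$ locally uniformly off $z^*$.

\emph{Step 2: choice of $g$.} For some $i$ we have $\xi^*\notin g_iF$. Otherwise, after passing to a subsequence, $g_ia=\xi^*$ for a fixed $a\in F$. The infinitely many elements $g_1^{-1}g_i$ then fix $a$ and a second point $a'\in F^+$. So $g_ia'=g_1a'\ne\xi^*$, which is impossible since $a'\ne z^*$.

Fix such an $i$, and put $t_0=w_i(\xi^*)$. Let $P$ be a closed ball about $\xi^*$, missing $g_iF$, on which $|w_i-t_0|<1/100$. Let $B$ be a ball about $z^*$, with closure missing $F$, so small that the given level continua through its points all leave it. Fix $m$ with $g_m(Z\setminus B)\subset\mathrm{int}\,P$.

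Choose a subinterval of $J_{x_m}$ at distance at least $1/10$ from $t_0$ and missing the finite set $w_m(g_iF)$. Each closed ball $\bar B(y,2^{-j})$ is covered by finitely many continua inside $B_y$. So regularity gives $y\in Y$, a continuum $D\subset B_y$, and a non-degenerate closed interval $I\subset w_m(D)$ inside that subinterval. On $B_y$ we have $|w_i-w_m|\le3/100$. Hence $|w_i-t_0|>1/20$ on $D$, and $D\cap P=\emptyset$. The compact set
\[
A'=\{z\notin\mathrm{int}\,P:w_m(z)\in I\}
\]
misses $g_iF\cup g_mF$.

Let $v_{n,i}$ and $v_{n,m}$ be obtained from $v_n$ by the changes of variable and affine normalizations that define $w_i$ and $w_m$. For large $n$, the function $v_{n,m}$ takes each value $t$ in the middle third of $I$ at a point of $D$. A level continuum runs from that point to $P$, and up to its arrival it lies in $A'$. Along it, $v_{n,i}$ varies by at least $1/50$. So $(v_{n,m},v_{n,i})(A')$ has area at least $|I|/150$. Take $g=g_i^{-1}g_m$ and $A=g_m^{-1}A'$.
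\end{proof}

\subsection{A Lower Bound for Energy}
\begin{prop}\label{loewner}
For each $\delta>0$ there is $c(\delta)>0$ with the following property. If $v:Z\to[0,1]$ is continuous and onto, and every component of every level set of $v$ has diameter at least $\delta$, then $e_K(v)\ge c(\delta)$ for all $K$.
\end{prop}

\begin{proof}
Suppose $\eta_n=e_{K_n}(v_n)\to0$ for such functions $v_n$. Put $p_n=2$. Put $a_n(k)=(1-\sqrt{\eta_n})^k$ for $k\le K_n$, and $a_n(k)=0$ otherwise. The root has weight one. By \eqref{adj}, $e_{K_n-j}(v_n)\le C^j\eta_n$, so \eqref{slow} holds. For each $R$,
\[
\E_n\big[\omega_{v_n}(x)^{-2}\,e_{K_n}(v_n;B(x,Rr_x))\big]\le C_R\sum_ka_n(k)\,\eta_n\le C_R\sqrt{\eta_n}.
\]
Let $\XX_n$ be the set where the bracketed quantity, with $R=R_n$, exceeds $1/R_n$. If $R_n\to\infty$ slowly, then $\Prob_n(\XX_n)\to0$.

Proposition \ref{select} gives blow-ups $w_n\to w$. By Lemma \ref{change} and \eqref{adj}, for each compact $A\subset Z\setminus F$ there are levels $j_n$ with $e_{j_n}(w_n;A)\to0$. By (E3), the $w_n$ have level continua as required in Lemma \ref{cross}. Moreover, $w_n$ takes each value in some interval of length $1/2$ in $[-1,1]$ on a continuum of diameter at least $c$. The limits of these continua are not contained in $F$. So $w$ takes an interval of values and is not locally constant.

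Take $g,A$ from Lemma \ref{cross}, and take $j_n$ for $A\cup gA$. For a suitable constant $l$,
\[
\mathrm{Area}\big((w_n,w_n\circ g)(A)\big)\le e_{j_n+l}(w_n;A)+e_{j_n+l}(w_n\circ g;A)\le Ce_{j_n}(w_n;A\cup gA).
\]
The right side tends to zero, a contradiction.
\end{proof}

\subsection{Recognizing the Sphere}
A \emph{compact piece} of a set is a non-empty, compact, relatively open subset.

\begin{theorem}\label{sphere}
Let $F$ be finite, and let $w:Z\setminus F\to\R$ be continuous, of finite energy, and not locally constant. If no level set of $w$ has a compact piece, then $Z$ is homeomorphic to $S^2$.
\end{theorem}

\begin{proof}
We repeatedly use the following consequence of the hypothesis. If a level set is intersected with a compact set $A\subset Z\setminus F$, then each component of the intersection meets the frontier of $A$. (Otherwise a relatively clopen subset would miss the frontier.) In particular, Lemma \ref{cross} applies with $v_n=w$. So $U=(w,w\circ g)$ maps some compact $A\subset Z\setminus(F\cup g^{-1}F)$ to a set of positive area. Let $A'$ be a compact neighborhood of $A$ in this domain.

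\emph{Step 1: finite fibers.} Put $\sigma(y)=\omega_w(y)+\omega_{w\circ g}(y)$. By finite energy and Lemma \ref{change}, the measures
\[
\frac1J\sum_{|y|\le J,\ B_y\cap A'\ne\emptyset}\sigma(y)^2\,\delta_{U(y)}
\]
converge along some sequence $J_m\to\infty$ to a finite measure $\nu$ on $\R^2$. We also have
\[
\#(A'\cap U^{-1}\zeta)\le\liminf_j\sum_{y\in V_j,\ B_y\cap A'\ne\emptyset}1_{U(B_y)}(\zeta).
\]
The right side is integrable by Fatou's lemma. So almost every fiber is finite.

Isolate a point of such a fiber by a set from a countable basis. We obtain an open set $O$ with $\bar O\subset A'$ and a closed square $Q_0$ missing $U(\partial O)$, with the following property. Put $R=O\cap U^{-1}Q_0$, a compact set. Then the set $T$ of interior points of $Q_0$ with exactly one preimage in $R$ has positive area. In Step 2, all preimages are taken in $R$.

\emph{Step 2: loops.} Let $L_t=R\cap\{w=t\}$. Each component of $L_t$ meets the preimage of the top or the bottom edge of $Q_0$. Let $s^*(t)$ be the least height reached by a component meeting the top edge, or the height of that edge if there is no such component. This function is lower semicontinuous, so its graph has zero area.

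Let $(t,s_1),(t,s_2)\in T$, with $s_1<s_2$, lie on the same side of this graph, and let $z_1,z_2$ be their preimages. If they lie above the graph, a continuum of $L_t$ spans the heights from $s^*(t)$ to the top. If they lie below it, a continuum of $L_t$ joins $z_2$ to the bottom. In either case, uniqueness of preimages forces the continuum to contain both $z_1$ and $z_2$. Its part between heights $s_1$ and $s_2$ is a retract of it, and so is connected. Every component of the preimage of the segment $\{t\}\times[s_1,s_2]$ contains $z_1$ or $z_2$. Hence this preimage is connected.

The same argument applies to horizontal lines. So there is $T_0\subset T$ of positive area such that, for any axis-parallel square with corners in $T_0$, the boundary of the square has connected preimage. We call these preimages \emph{loops}.

\emph{Step 3: blowing up.} Choose a density point of $T_0$ at which $\nu$ has a finite derivative $\Delta$, and take it as the origin. Define a continuous map $\pi:Z\to S^2=\R^2\cup\{\infty\}$ as follows. On $R$ it is $U$, followed by a map that collapses $\partial Q_0$ to $\infty$, is a homeomorphism from the interior of $Q_0$ onto $\R^2$, and is the identity near $0$. Off $R$ it equals $\infty$.

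The indicator functions of $T_n=nT_0$ tend to $1$ in $L^1_{loc}$. The dilates $\nu_n$ of $\nu$ by $n$, multiplied by $n^2$, tend to $\Delta$ times area. Choose three points of $T_n$ converging to three distinct points of $\R^2$. Choose $h_n\in G$ making their preimages uniformly separated, and put $\pi_n=n\,(\pi\circ h_n^{-1})$. So we have three uniformly separated \emph{marked} points in $Z$. Pass to a subsequence along which the sets $\{(\pi_nz,z):z\in Z\}$ converge to a closed set $\Psi\subset S^2\times Z$. It projects onto both factors.

We claim that $\Psi$ is the graph of a map $S^2\to Z$. Fix $\zeta\in\R^2$, and fix $\eps$ smaller than the separation of the marked points. Take $\delta$ from (S). Use the sup norm on $\R^2$. Choose $b$ so that the square of radius $2b$ about $\zeta$ contains at most one of the three limit points, and let $0<a<b$.

By Fubini's theorem there are $\zeta_n\to\zeta$ and compact sets $H_n\subset[a,b]$ such that $\int_{H_n}d\rho/\rho\ge\frac12\log(b/a)$, and such that each square about $\zeta_n$ with radius in $H_n$ has its corners in $T_n$. Put
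\[
\Phi_n(r)=\int_{H_n\cap[0,r]}\frac{d\rho}{\rho}\Big/\int_{H_n}\frac{d\rho}{\rho},\qquad v_n=\Phi_n(\|\pi_n-\zeta_n\|).
\]
By boundary bumping, every component of a level set of $v_n$ contains a loop $\{\|\pi_n-\zeta_n\|=\rho\}$ with $\rho\in H_n$. We have $|\Phi_n'(r)|\le2/(r\log(b/a))$. So Lemma \ref{change}(b), applied with $J=J_m-l_{h_n^{-1}}$ and $m\to\infty$, gives
\[
\liminf_je_j(v_n)\le\frac{C}{\log^2(b/a)}\int_{a\le\|\zeta'-\zeta_n\|\le b}\frac{d\nu_n(\zeta')}{\|\zeta'-\zeta_n\|^2}.
\]
Here $C$ is independent of $n,a,b$. As $n\to\infty$, the right side tends to at most $C\Delta/\log(b/a)$. Choose $a$ so that this is less than $c(\delta)$. By Proposition \ref{loewner}, for each large $n$ one of these loops has diameter less than $\delta$.

The outer side of this loop contains two marked points. By (S), its inner side has diameter less than $\eps$. The inner side contains the $\pi_n$-preimage of a fixed neighborhood of $\zeta$. So the fiber of $\Psi$ over $\zeta$ has diameter at most $\eps$. For $\zeta=\infty$ we argue in the same way with squares centered near $0$, first taking $a$ large and then $b$ large. This proves the claim.

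Thus $\Psi:S^2\to Z$ is a continuous surjection. Suppose $\Psi\zeta=\Psi\zeta'=z$. Join corresponding approximating points of $Z$ by arcs that shrink to $z$. Their $\pi_n$-images subconverge to a continuum in $\Psi^{-1}z$ containing $\zeta$ and $\zeta'$. So the fibers of $\Psi$ are connected. Since $Z\setminus\{z\}$ is connected, so is its preimage, and no fiber separates $S^2$. By Moore's theorem \cite{moore}, $Z$ is homeomorphic to $S^2$.
\end{proof}

\section{Pattern Rigidity}

\subsection{An Invariant of Pattern-Preserving Maps}
Let $u:Z\to[0,1]$ be continuous and onto. Consider the intervals $I=2^{-l}[i-2,i+2]$, for $l\ge0$ and $i\in\mathbb Z$. A \emph{band} over $I$ is a component of $u^{-1}I$ on which $u$ takes a value in $2^{-l}[i-1,i+1]$. Its \emph{height} is $2^{-l}$. Put
\[
\beta_p(u)=\sum_{\text{bands}}(\text{height})^p+\sum_{L\in\LL}\osc(u,L)^p,\qquad S_p(u)=\sum_{x\in V}\omega_u(x)^p .
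\]
Clearly $\beta_p(u\circ f)=\beta_p(u)$ for every homeomorphism $f$ that permutes $\LL$.

\begin{lemma}\label{beta}
$\beta_p(u)\le CS_p(u)$.
\end{lemma}

\begin{proof}
Given a band of height $2^{-l}$, take a point $z$ as in the definition. Take the least $k$ with $\osc(u,B(z,2\lambda2^{-k}))<2^{-l}$. The band contains $B(z,2^{-k})$. By minimality of $k$, the point $z$ lies in some $B_x$ with $r_x\asymp2^{-k}$ and $\omega_u(x)\ge2^{-l}$. Bands of one height have bounded overlap, so boundedly many of them are assigned to each $x$. Now sum over $l$. For the second sum, assign to $L$ a ball $B_x\supset L$ of comparable diameter.
\end{proof}

\begin{lemma}\label{test}
Let $E_0,E_1$ be disjoint continua and let $p>ACD(Z)$. There is a continuous $u:Z\to[0,1]$, equal to $i$ on $E_i$, such that $S_p(u\circ f^{-1})<\infty$ for all $f\in QI(G)$, and all the sets $\{u\ge t\}$ and $\{u\le t\}$ are connected.
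\end{lemma}

\begin{proof}
Start with a $d'$-Lipschitz function $u_0:Z\to[0,1]$ equal to $i$ on $E_i$, with $d'$ as in \eqref{lip}. Let $u_1(z)$ be the largest $t$ such that $z$ is joined to $E_1$ by a continuum in $\{u_0\ge t\}$. Let $u(z)$ be the least $t$ such that $z$ is joined to $E_0$ by a continuum in $\{u_1\le t\}$. Neither operation increases the oscillation on any continuum. So $u$ is continuous, and \eqref{lip}, applied to the push-forward of $d'$ by $f$, gives $S_p(u\circ f^{-1})<\infty$.

The sets $\{u\le t\}$ and $\{u_1\ge t\}$ are connected by construction. The set $\{u\ge t\}$ is the union of $\{u_1\ge t\}$ with some components of $\{u_1<t\}$, so it is connected too.
\end{proof}

\subsection{The Main Theorem}
\begin{theorem}\label{main}
Suppose that $ACD(\partial G)\le2$ and that $\LL$ has no cut pair. Then $PPQI(G,\LL)$ is uniform, or $\partial G$ is homeomorphic to $S^2$.
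\end{theorem}

\begin{proof}
Assume the group is not uniform, and take $E_0,E_1,f_m$ from Lemma \ref{degen}. Let $p_n=2+1/n$, and let $u^{(n)}$ be given by Lemma \ref{test} for $p_n$. If $d(f_mE_0,f_mE_1)<2^{-k}$, then $S_{p_n}(u^{(n)}\circ f_m^{-1})\ge k$. Meanwhile $\beta_{p_n}(u^{(n)}\circ f_m^{-1})$ is finite and independent of $m$. So we can choose $u_n=u^{(n)}\circ f_{m(n)}^{-1}$ with
\[
\beta_{p_n}(u_n)/S_{p_n}(u_n)\to0 .
\]
Let $\XX_{n,R}$ be the set of $x$ for which $B(x,Rr_x)$ contains a set of diameter at least $r_x/R$ of one of two kinds:
\begin{itemize}
\item a band of $u_n$ of height at least $\omega_{u_n}(x)/R$;
\item a member $L\in\LL$ with $\osc(u_n,L)\ge\omega_{u_n}(x)/R$.
\end{itemize}
Each band or member of $\LL$ serves at most $C_R$ vertices. So, with $a_n\equiv1$, we have $\Prob_n(\XX_{n,R})\le C_R\,\beta_{p_n}(u_n)/S_{p_n}(u_n)$. Apply Proposition \ref{select} with $\XX_n=\XX_{n,R_n}$, where $R_n\to\infty$ slowly. We get $w_n\to w$ on $Z\setminus F$, with $w$ of finite energy. It has three further properties.

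\emph{(i) $w$ is not constant.} Take two points of $B_{x_n}$ whose values differ by at least $\omega_{u_n}(x_n)/2$. Their superlevel and sublevel continua contain $f_{m(n)}E_1$ and $f_{m(n)}E_0$ respectively. By (E3), the images of these continua under $g_{x_n}$ subconverge to non-degenerate continua. Off $F$, the values of $w$ on the two limits differ by at least $1/2$.

\emph{(ii) $w$ is constant on each $L\in\LL$ that misses $F$.} Otherwise, by (E1) and (E2), the set $g_{x_n}^{-1}L\in\LL$ would place $x_n$ in $\XX_{n,R}$ for a fixed $R$.

\emph{(iii) No level set of $w$ has a compact piece.} Otherwise there are a point $z$, an open set $O\ni z$ with $\bar O\subset Z\setminus F$, and $\eps\in(0,1)$ such that $|w-w(z)|>\eps$ on $\partial O$. For large $n$, take a band of $u_n$ of height between $\eps\omega_{u_n}(x_n)/16$ and $\eps\omega_{u_n}(x_n)/8$ for which $g_{x_n}^{-1}z$ is a point as in the definition. Its image under $g_{x_n}$ lies in $O$ and contains a fixed neighborhood of $z$. Again $x_n\in\XX_{n,R}$ for a fixed $R$.

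If $w$ is not locally constant, Theorem \ref{sphere} gives $Z\cong S^2$. So suppose it is locally constant. By (i) and (ii), we can partition $Z\setminus F$ into non-empty open sets $O_1,O_2$ so that each $L$ missing $F$ lies in one of them. Since $Z$ is locally connected without cut points, $Z\setminus F$ has finitely many components. Since $Z$ is connected, some $z\in F$ lies in the closure of a component of $O_1$ and of a component of $O_2$.

Take $g_k$ satisfying \eqref{elev} for $(z,2^{-k})$. Along a subsequence, $g_kF$ converges to a pair $\{a,b\}$. Along a further subsequence, the partitions $(g_kO_1,g_kO_2)$ stabilize on each compact subset of $Z\setminus\{a,b\}$. Both parts survive in the limit, because both contain points at every small distance from $z$. So $\{a,b\}$ is a cut pair of $\LL$, contrary to hypothesis.
\end{proof}

\section{The Second $\ell^2$-Betti Number}\label{betti}
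This section is independent of Sections 3 and 4. It supplies the dimension bound needed for Theorem \ref{onerel}.

\begin{prop}\label{b2}
If $G$ is the fundamental group of a finite aspherical $2$-complex and $b_2^{(2)}(G)=0$, then $ACD(\partial G)\le2$.
\end{prop}

Assume throughout the section that $Q=ACD(Z)>2$, so that $1<Q'<2$. We shall magnify a family of curves at random places. The result will be a family of essential loops too widely spread to be compatible with $b_2^{(2)}=0$. The scheme is related to Furstenberg's zooming processes \cite{fur}.

\subsection{Profiles of Loops}
Write $|g|$ for word length, and let $\tau$ be the parameter of the visual metric. For $g\in G$ choose $\hat g\in Z$ such that $g$ is uniformly close to the ray $[1,\hat g)$. Put $r_g=\Lambda e^{-\tau|g|}$, with $\Lambda$ a large constant. Write
\[
h\preceq g\ \text{ if }\ d(\hat h,\hat g)+r_h\le r_g,\qquad h\ll g\ \text{ if }\ d(\hat h,\hat g)+r_h\le r_g/2 .
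\]
Two balls, or the corresponding elements, are \emph{separated} if the distance between the centers exceeds the sum of the radii. They are \emph{well separated} if it exceeds ten times that sum. If $h\preceq g$, then $|g^{-1}h|=|h|-|g|+O(1)$. Comparing Gromov products gives:

\smallskip
\noindent{\bf (H)} If $h\ll g$ and $h'\not\preceq g$, then each geodesic $[h,h']$ passes within a bounded distance of $g$.
\smallskip

Let $X$ be the universal cover of the complex. By \cite{bm}, $\dim Z=1$ and $H^2_c(X;\mathbb Z)\cong\check H^1(Z;\mathbb Z)$. For each of finitely many orbit representatives $\sigma$ of $2$-cells, let $\theta_\sigma:Z\to S^1$ represent the class of the dual cochain. The \emph{profile} of a closed path $\gamma$ in $Z$ is the integer-valued function
\[
f_\gamma(g)=\sum_\sigma|\deg(\theta_\sigma\circ g^{-1}\circ\gamma)|.
\]
Suppose a finitely supported real $2$-cochain $\psi$ represents the class of $\theta:Z\to S^1$. Then
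\begin{equation}\label{rep}
|\deg(\theta\circ\gamma)|\le\sum_g\max_\sigma|\psi(g\sigma)|\,f_\gamma(g).
\end{equation}
For large $k$, one such $\psi$ is obtained as follows. Give a vertex near $g$ the value $\theta(\hat g)$. Take the angle increments along the edges outside the $k$-ball, extend them by zero, and take the coboundary. This describes the connecting homomorphism. The cochain $\psi$ is supported near the $k$-sphere. Near $g$ it is bounded by a constant times the oscillation of $\theta$ on $B(\hat g,Cr_g)$.

\begin{lemma}\label{push}
a) There are finitely supported $\rho:G\to[0,1]$, with $\sum\rho^2$ arbitrarily small, such that $f_\gamma(g)\le\sum_s\rho(s)f_\gamma(gs)$ for all $g,\gamma$.\\
b) Let $p>Q$. For large $k$ there are $\beta_k:G\to[0,1]$, supported where $|s|=k+O(1)$, such that $\sum\beta_k^p\to0$ and
\[
f_\gamma(g)\le\sum_{s:\ gs\ll g}\beta_k(s)f_\gamma(gs)
\]
for all $\gamma$ and all $g$ with $r_g\le1$.
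\end{lemma}

\begin{proof}
(a) There are no non-zero $\ell^2$ $2$-cycles on $X$. So the finitely supported coboundaries are dense in the $\ell^2$ $2$-cochains. Apply \eqref{rep} to each $\theta_\sigma$.

(b) Cover $Z$ by finitely many small open sets $O_i$. Choose $d'$-Lipschitz maps $\theta_{\sigma,i}$ that are homotopic to $\theta_\sigma$ and constant on $O_i$. Let $\beta_k$ be the sum of the coefficients in \eqref{rep} for their level $k$ cochains. By \eqref{lip}, $\sum\beta_k^p\to0$. Since $\Lambda$ is large, for each $g$ some $O_i$ contains $g^{-1}(Z\setminus B(\hat g,r_g/8))$. Use that $i$.
\end{proof}

\begin{lemma}\label{balls}
Let $S$ be a finite subset of $V$ or of $G$. Suppose that to each member, with center $z$ and radius $r$, are attached two well separated balls in $B(z,Cr)$ whose radii are comparable to $r$. Then at least $c|S|$ of the attached balls are pairwise separated.
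\end{lemma}

\begin{proof}
Select separated balls greedily, in order of increasing radius, and let $Y$ be the set of their centers. For each member of $S$, the set $Y$ has two points within $Cr$ of $z$ and at least $cr$ apart. Take increasing maximal $2^{-k}$-separated subsets $Y_k\subset Y$. Some point within $Cr$ of $z$ first enters $Y_k$ at a scale $2^{-k}\asymp r$. Each point of $Y$ is charged in this way boundedly often.
\end{proof}

A \emph{family at $g$} is a finite measure $\mu$ on pointwise limits $f$ of profiles on $\{h\preceq g_0\}$, where $g\preceq g_0$ and $g_0$ is fixed in the next lemma. We require two things of it. Its \emph{flux} $\phi_\mu(h)=\int f(h)\,d\mu$ equals $1$ at $g$. And for some $m\ge1$, its \emph{multiplicity}, we have $m\le f(g)<2m$ almost everywhere. Flux satisfies the inequalities of Lemma \ref{push}, whenever all the terms are defined.

\begin{lemma}\label{start}
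For each $q_+>Q'$ there are $g_0$ with $r_{g_0}\le1$ and a family $\mu_0$ at $g_0$ such that $\sum_{h\preceq g_0}\phi_{\mu_0}(h)^{q_+}<\infty$.
\end{lemma}

\begin{proof}
Choose $p<Q$ with $p'<q_+$. For small $d_0$, the combinatorial $p$-modulus at level $k$ of the curves of diameter at least $d_0$ does not tend to zero. This is the theorem of Keith--Kleiner and Carrasco Piaggio \cite{car}; see also \cite{bk1}. By convex duality, the numbers
\[
M_k=\min_\mu\sum_{y\in V_k}\mu\{\gamma:\gamma\cap B_y\ne\emptyset\}^{p'}
\]
do not tend to infinity. Here $\mu$ ranges over probability measures on these curves. So $M_k\le C\min_{j\le k}M_j$ for infinitely many $k$.

For such $k$, take a minimizing measure. Replace each curve by a path that follows a simple chain of level $k$ balls meeting it, has endpoints at least $d_0/2$ apart, and is built from one arc of diameter $O(2^{-k})$ for each ball. For $|x|\le k-C$, let $n(x)$ be the expected maximal number of non-overlapping subpaths of diameter $r_x$ that meet $B_x$. Expanding these subpaths by $g_x$ shows that the terms of $M_k$ with $y\in4B_x$ sum to at least $c\,n(x)^{p'}M_{k-|x|}\ge c\,n(x)^{p'}M_k$.

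Each subpath has two distant ends. So near $x$ there are $y_1,y_2$, a bounded number of levels deeper, with $n(y_i)\ge c\,n(x)$ and with $4B_{y_1},4B_{y_2}$ well separated. Lemma \ref{balls} gives $\#\{x:n(x)\ge t\}\le Ct^{-p'}$. Hence $\sum n(x)^{q_+}\le C$, uniformly in $k$.

It remains to close the paths. Any two points $a\ne b$ lie on a simple closed curve $\alpha_1\cup\alpha_2$, where the $\alpha_i$ are arcs from $a$ to $b$. Since $\dim Z=1$, some $\theta:Z\to S^1$ has degree one on this curve. For $i=1,2$, it is homotopic to a map that is constant near $\alpha_i$. A path with endpoints close to $a,b$ can be closed up along $\alpha_1$ or along $\alpha_2$, and on one of the two resulting loops $\theta$ has non-zero degree. By \eqref{rep}, that loop has $f_\gamma(g_0)\ge1$ for some $g_0$ in a fixed finite set, with $B(\hat g_0,Cr_{g_0})$ missing the closing path. By compactness of the set of possible endpoints, a single $g_0$ works with probability at least $c$, for infinitely many $k$.

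For $h\preceq g_0$, the maps $\theta_{\sigma,i}\circ h^{-1}$ from Lemma \ref{push} bound the mean of $f_\gamma(h)$ by $C\sum n(x)$. This sum is over boundedly many $x$ near $\hat h$ with $r_x\asymp r_h$. Let $k\to\infty$ and take a weak limit. Finally restrict to one dyadic range of $f(g_0)$ and normalize.
\end{proof}

\subsection{One Step of Magnification}
Fix $q\in(Q',2)$. We choose constants in this order: a small $\eps$, a large $K$, a small $\delta$, exponents $p\in(Q,Q+1)$ and $q_+\in(Q',(Q'+q)/2)$, a large $k$, and finally $\rho$ from Lemma \ref{push}(a). Let $\nu$ be the average of $\beta_k^p$, $\rho^2$ and the uniform probability on the generators. Put
\[
\pi(g)=\sup\Big\{\prod\tfrac12\nu(s_i):g=s_1\cdots s_n\Big\}.
\]
Then $\sum\pi\le2$, $\pi(gh)\ge\pi(g)\pi(h)$, and $\pi\ge\max(\beta_k^p,\rho^2)/6$. For a measure $\mu$ carried by a family at $g$, define
\[
\kappa(\mu)=\sum_{h\preceq g}\phi_\mu(h)^q\,\pi(g^{-1}h)^\eps .
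\]

\begin{lemma}\label{step}
Let $\mu$ be a family at $g$, of multiplicity $m$, with $\kappa(\mu)<\infty$. There is a restriction $\mu'$ of $\mu$, with $\phi_{\mu'}(g)\ge1/2$, and there is $\kappa\ge K$ such that, for $\mu'$-almost every $f$,
\begin{equation}\label{curve}
\sum_{h\preceq g}f(h)\,\phi_{\mu'}(h)^{q-1}\pi(g^{-1}h)^\eps\le\kappa^2f(g).
\end{equation}
Moreover there are $t>0$, $b\ge\log K$, and $n\ge1$ pairwise separated \emph{children} $h\preceq g$, each with a family $\mu_h\le\mu'/t$ at $h$ of multiplicity $m_h$. The numbers $\kappa$, $n$, $t^{\pm1}$, $(m_h/m)^{\pm1}$ and $1/\pi(g^{-1}h)$ are at most $e^{Cb}$. The step is of one of two types.

\emph{Wild:} $nt^{q_+}\ge e^{cb}$.

\emph{Calm:} $nt^{q_+}\ge e^{-\delta b}$ and $(nt)^{q-1}\pi(g^{-1}h)^\eps\ge e^{cb}$. Also $h\ll g$, $|g^{-1}h|=k+O(1)$, and $b$ is bounded in terms of $k$ and the earlier constants.

The constants $c,C$ do not depend on $K,\delta,p,q_+,k,\rho$.
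\end{lemma}

\begin{proof}
Put $\kappa=\max(K,\kappa(\mu))$, and discard the $f$ that violate \eqref{curve} for the current measure. This removes flux at most $1/\kappa$ at $g$. If $\kappa=K$, stop and call the step calm. Otherwise, if the new measure has $\kappa(\mu')\ge\kappa/2$, stop and call the step wild. Otherwise repeat. The total loss of flux is at most $3/K$. Write $\phi=\phi_{\mu'}$.

In each case we shall find $n$ separated elements $h$ with $\phi(h)\ge t'$ and $\pi(g^{-1}h)\ge e^{-\varphi}$, where $\varphi\ge0$. We put $b=\log\kappa+|\log t'|+\varphi$. Profiles with $f(h)<t'f(g)/2$ contribute at most $t'/2$ to $\phi(h)$. By \eqref{curve}, $f(h)\le e^{Cb}f(g)$. So some dyadic range of $f(h)$ carries flux at least $t=t'/(Cb)$, and normalizing it gives $\mu_h$. Also $n\,t'^qe^{-\eps\varphi}\le\kappa$. This gives the bounds by $e^{Cb}$.

\emph{Wild case.} Apply Lemma \ref{push}(b) at a fixed large level $k_1$, with exponent $Q+1$, and write $\beta$ for the resulting weight. Call $h$ a \emph{fork} if two well separated elements $hs\ll h$ occurring in that inequality have flux at least $\phi(h)/(2\sum\beta)$. If $h$ is not a fork, the number of elements with that much flux is bounded independently of $k_1$. So one of them has flux at least $c\,\phi(h)/\max\beta$. It is assigned to boundedly many $h$, again independently of $k_1$. Choose $k_1$ large and then $\eps$ small. Then non-forks contribute at most half of $\kappa(\mu')$.

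Sort the forks dyadically by $\phi$ and by $\pi$, and apply Lemma \ref{balls}. This gives children with $n\,t'^qe^{-\eps\varphi}\ge\kappa/(Cb^4)$. If $t\le1$, use $q-q_+\ge c$. If $t>1$, use $nt^{q_+}\ge\max\big(t,(nt^q)^{q_+/q}\big)$. In either case $nt^{q_+}\ge e^{cb}$ when $K$ is large.

\emph{Calm case.} We have $\sum_{gs\ll g}\beta_k(s)\phi(gs)\ge1/2$. Sort the terms dyadically by $\beta_k$ and by $\phi$. We get separated children with $\beta_k\asymp e^{-B}$, $\varphi=pB+O(1)$ and $ne^{-B}t'\ge1/(Cb^4)$. As $k\to\infty$, we have $B\to\infty$. Put $T=\log(1/t)$. Up to errors $o(b)$,
\[
B+T\le\log n\le\min(pB,\ qT+\eps pB).
\]
The upper bounds come from $\sum\beta_k^p\le1$ and $\kappa(\mu')\le K$. For small $\eps$, it follows that $B\asymp T\asymp b$, $\log(nt)\ge B-o(b)$, and $\log n\ge p'T-o(b)$. The stated inequalities follow once $p'$ and $q_+$ are close to $Q'$ and $k$ is large. Finally, $B$ takes finitely many values for each $k$.
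\end{proof}

\subsection{Proof of Proposition \ref{b2}}
Start from $(g_0,\mu_0)$, and apply Lemma \ref{step} repeatedly, choosing a child uniformly at random. Index the data of the $j$-th step by $j$. Put $\phi_j=\phi_{\mu_j'}$ and $\pi_j=\pi(g_j^{-1}g_{j+1})$.

\emph{Good times.} Distinct histories of length $L$ end at distinct $g_L$, and $\phi_{\mu_0}(g_L)\ge\prod_{j<L}t_j$. So Lemma \ref{start} bounds $\E\prod_{j<L}n_jt_j^{q_+}$ independently of $L$. By Jensen's inequality,
\[
c\,\E\sum_{\text{wild }j<L}b_j\le\delta\,\E\sum_{\text{calm }j<L}b_j+O(1).
\]
Define
\[
X_j=\log\frac{m_{j+1}}{m_j}+\begin{cases}cb_j&\text{if step }j\text{ is calm},\\-C_1b_j&\text{if step }j\text{ is wild},\end{cases}
\]
with $C_1$ a large constant. Then $X_j\le0$ at wild steps. Also $X_j\le A$ always, where $A\ge1$ does not depend on $\rho$. Profiles are integer-valued, so $m_L\ge1$ and $\sum_{j<L}\log(m_{j+1}/m_j)\ge-\log m_0$. If $K$ is large and $\delta$ is small, we conclude that $\E\sum_{j<L}X_j\ge2L$ for large $L$.

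Call $N$ \emph{good} if $\sum_{i=j}^N(X_i-1)\ge0$ for all $j\le N$. The running maximum of the partial sums of $X_i-1$ increases only at good times, and then by at most $A$. (This is Pliss' argument.) So there are arbitrarily large $N$ with $\Prob(N\text{ good})\ge1/(2A)$.

If $N$ is good, then step $N$ is calm, and at least $N/A$ of the steps $0,\dots,N$ are calm. By (H), for large $N$ we then have $g_Ns\preceq g_0$ whenever $\rho(s)>0$. Fix such an $N$. Let $E_j(s)$ be the event that $N$ is good, $g_Ns\preceq g_j$, and, if $j<N$, $g_Ns\not\preceq g_{j+1}$. Put
\[
\lambda_j(s)=\E\big[1_{E_j(s)}\,\phi_N(g_Ns)\big].
\]
Since $\phi_N(g_N)\ge1/2$, Lemma \ref{push}(a) gives
\begin{equation}\label{block}
\frac1{4A}\le\sum_{j\le N}\sum_s\rho(s)\lambda_j(s).
\end{equation}
From now on, constants may depend on every choice except $\rho$ and $N$.

\emph{Few histories contribute to a given $s$.} Let $j'$ be the first calm index with $j<j'<N$. Put
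\[
W_j=\prod_{j'\le i<N}n_i\prod_{\text{wild }i,\ j'\le i<N}\frac{\pi_i}4,
\]
and put $W_j=1$ if there is no such index. Condition on the history up to $g_{j'}$. On $E_j(s)$, fact (H) places $g_N^{-1}g_{j'}$ near the geodesic $[1,s]$. The length of this element is determined, up to $C(N-j)$, by the ordered list of wild increments $g_i^{-1}g_{i+1}$ with $j'\le i<N$. So each list allows at most $C(N-j)$ continuations. Each continuation has conditional probability $\prod_{j'\le i<N}n_i^{-1}$. The sum of $\prod\pi_i/4$ over all lists is at most $2$. Hence
\[
\E[1_{E_j(s)}W_j]\le C(N-j+1)^2 .
\]

\emph{The energy of one history.} We have $\mu_N'\le D\mu_j'$, where $D=\prod_{j\le i<N}t_i^{-1}$. Integrating \eqref{curve} for step $j$ against $\mu_N'$ gives
\[
\sum_{h\preceq g_j}\phi_N(h)^q\pi(g_j^{-1}h)^\eps\le D^{q-1}\kappa_j^2\,\phi_N(g_j)\le2D^{q-1}\kappa_j^2\,\frac{m_j}{m_N}.
\]
Also $\pi(g_j^{-1}g_Ns)\ge\pi(s)\prod_{j\le i<N}\pi_i$. So if $N$ is good, Lemma \ref{step} and the choice of $C_1$ give
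\[
W_j^{1-q}\sum_{s:\ g_Ns\preceq g_j}\phi_N(g_Ns)^q\pi(s)^\eps\le C\exp\Big(-\sum_{i=j}^NX_i\Big)\le Ce^{-(N-j)}.
\]

H\"older's inequality combines the two estimates:
\[
\sum_s\lambda_j(s)^q\pi(s)^\eps\le C(N-j+1)^2e^{-(N-j)}.
\]
Since $\pi\ge\rho^2/6$ and $q'>2$, for small $\eps$ we have $\rho^{q'}\pi^{-\eps q'/q}\le C\rho^2$. Applying H\"older's inequality to \eqref{block} now gives
\[
\frac1{4A}\le C\Big(\sum\rho^2\Big)^{1/q'}.
\]
Neither $A$ nor $C$ depends on $\rho$. This contradicts Lemma \ref{push}(a). \qed

\section{Examples and Consequences}

\subsection{Pattern Rigidity and Model Geometries}
\begin{cor}\label{model}
Suppose that $ACD(\partial G)\le2$, that $\partial G\not\cong S^2$, and that $\LL$ has no cut pair. Then $P=PPQI(G,\LL)$ is locally compact and totally disconnected, and acts properly and cocompactly on a connected locally finite graph. If $(G',\LL')$ is related to $(G,\LL)$ by a pattern-preserving quasi-isometry, then $G'$ maps with finite kernel onto a cocompact lattice in $P$.
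\end{cor}

\begin{proof}
By Theorem \ref{main}, $P$ is uniform. It is therefore a closed, locally compact subgroup of $Homeo(Z)$ that acts properly and cocompactly on triples. The group $G'$ acts on $Z$ through $P$, also properly and cocompactly on triples. This proves the last assertion.

If $\LL\ne\emptyset$, then $P$ is totally disconnected by \cite[Section 3.1]{mj}. In general $P$ is a non-amenable hyperbolic locally compact group, and its faithful action on $Z$ shows that it has no non-trivial compact normal subgroup. So $P$ is totally disconnected, or it acts transitively on a rank one symmetric space \cite{ccmt}. In the latter case $Z$ is $S^1$ or $S^2$. For $\LL=\emptyset$, both are excluded. A Cayley--Abels graph of $P$ is the required graph.
\end{proof}

In particular, the stabilizer of suitably many members of $\LL$ is compact, and has finite orbits on $\LL$. This answers Problem 2 of \cite{mj} for these pairs. One cannot conclude that $G$ has finite index in $P$, as thick Fuchsian buildings show \cite{bp1}.

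Cannon's conjecture has been proved in the preprint \cite{cannon}. Granting that result, the remaining case of Theorem \ref{main} is that $G$ acts geometrically on $\mathbb H^3$. Biswas' theorem \cite{bi} then applies to every non-empty pattern. So, for one-ended $G$ with $ACD(\partial G)\le2$ and $\LL$ without cut pairs, uniformity fails exactly when $\LL$ is empty and $G$ acts geometrically on $\mathbb H^3$. None of our numbered results uses \cite{cannon}.

\subsection{One-Relator and Free-by-Cyclic Groups}
\begin{theorem}\label{onerel}
Let $G$ be a one-relator group, or the mapping torus of an injective endomorphism of a finitely generated free group. Suppose that $G$ is hyperbolic and one-ended, does not split over a two-ended subgroup, and is not virtually a surface group. Then $QI(G)$ is uniform. All finitely generated groups quasi-isometric to $G$ act properly and cocompactly on one connected locally finite graph.
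\end{theorem}

\begin{proof}
A one-relator group is virtually torsion-free \cite{fks}. By Lyndon's identity theorem, a torsion-free subgroup of finite index has a finite aspherical $2$-complex. Its second $\ell^2$-Betti number vanishes \cite{dl}. A mapping torus also has a finite aspherical $2$-complex, and all its $\ell^2$-Betti numbers vanish \cite{luck}. So $\dim\partial G=1$, and $ACD(\partial G)\le2$ by Proposition \ref{b2}. By \cite{bow}, $\partial G$ has no cut pair. Apply Theorem \ref{main} and Corollary \ref{model} with $\LL=\emptyset$.
\end{proof}

The same proof applies to every one-ended hyperbolic group that virtually has a finite aspherical $2$-complex with $b_2^{(2)}=0$. For all such groups, including those that do split, $PPQI(G,\LL)$ is uniform for every pattern $\LL$ without cut pairs.

\begin{thebibliography}{99}
\bibitem{bs} I. Benjamini and O. Schramm, Recurrence of distributional limits of finite planar graphs, Electron. J. Probab. 6 (2001).
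\bibitem{bm} M. Bestvina and G. Mess, The boundary of negatively curved groups, J. Amer. Math. Soc. 4 (1991).
\bibitem{bi} K. Biswas, Flows, fixed points and rigidity for Kleinian groups, Geom. Funct. Anal. 22 (2012).
\bibitem{bonk} M. Bonk and B. Kleiner, Quasi-hyperbolic planes in hyperbolic groups, Proc. Amer. Math. Soc. 133 (2005).
\bibitem{bkm} M. Bonk, B. Kleiner and S. Merenkov, Rigidity of Schottky sets, Amer. J. Math. 131 (2009).
\bibitem{bk1} M. Bourdon and B. Kleiner, Combinatorial modulus, the combinatorial Loewner property, and Coxeter groups, Groups Geom. Dyn. 7 (2013).
\bibitem{bk2} M. Bourdon and B. Kleiner, Some applications of $\ell_p$-cohomology to boundaries of Gromov hyperbolic spaces, Groups Geom. Dyn. 9 (2015).
\bibitem{bp1} M. Bourdon and H. Pajot, Rigidity of quasi-isometries for some hyperbolic buildings, Comment. Math. Helv. 75 (2000).
\bibitem{bp2} M. Bourdon and H. Pajot, Cohomologie $\ell_p$ et espaces de Besov, J. Reine Angew. Math. 558 (2003).
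\bibitem{bow} B. Bowditch, Cut points and canonical splittings of hyperbolic groups, Acta Math. 180 (1998).
\bibitem{ccmt} P.-E. Caprace, Y. Cornulier, N. Monod and R. Tessera, Amenable hyperbolic groups, J. Eur. Math. Soc. 17 (2015).
\bibitem{car} M. Carrasco Piaggio, On the conformal gauge of a compact metric space, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013).
\bibitem{cmac} C. Cashen and N. Macura, Line patterns in free groups, Geom. Topol. 15 (2011).
\bibitem{cm} C. Cashen and A. Martin, Quasi-isometries between groups with two-ended splittings, arXiv:1601.07147.
\bibitem{cehm} D. Cohen-Steiner, H. Edelsbrunner, J. Harer and Y. Mileyko, Lipschitz functions have $L_p$-stable persistence, Found. Comput. Math. 10 (2010).
\bibitem{dl} W. Dicks and P. Linnell, $L^2$-Betti numbers of one-relator groups, Math. Ann. 337 (2007).
\bibitem{fks} J. Fischer, A. Karrass and D. Solitar, On one-relator groups having elements of finite order, Proc. Amer. Math. Soc. 33 (1972).
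\bibitem{fur} H. Furstenberg, Ergodic fractal measures and dimension conservation, Ergodic Theory Dynam. Systems 28 (2008).
\bibitem{gro} M. Gromov, Asymptotic invariants of infinite groups, LMS Lecture Notes 182, 1993.
\bibitem{hk} J. Heinonen and P. Koskela, Quasiconformal maps in metric spaces with controlled geometry, Acta Math. 181 (1998).
\bibitem{kk} M. Kapovich and B. Kleiner, Hyperbolic groups with low-dimensional boundary, Ann. Sci. \'Ec. Norm. Sup\'er. 33 (2000).
\bibitem{luck} W. L\"uck, $L^2$-Betti numbers of mapping tori and groups, Topology 33 (1994).
\bibitem{mj} M. Mj, Pattern rigidity and the Hilbert--Smith conjecture, arXiv:0906.4243.
\bibitem{moore} R. L. Moore, Concerning upper semi-continuous collections of continua, Trans. Amer. Math. Soc. 27 (1925).
\bibitem{msw} L. Mosher, M. Sageev and K. Whyte, Quasi-actions on trees II, Mem. Amer. Math. Soc. 214 (2011).
\bibitem{cannon} OpenAI, A modulus proof of Cannon's conjecture, preprint, September 2026, github.com/openai/math.
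\bibitem{raj} K. Rajala, Uniformization of two-dimensional metric surfaces, Invent. Math. 207 (2017).
\bibitem{schramm} O. Schramm, Transboundary extremal length, J. Anal. Math. 66 (1995).
\bibitem{sch} R. Schwartz, Symmetric patterns of geodesics and automorphisms of surface groups, Invent. Math. 128 (1997).
\bibitem{swa} G. A. Swarup, On the cut point conjecture, Electron. Res. Announc. Amer. Math. Soc. 2 (1996).
\bibitem{why} G. T. Whyburn, Analytic Topology, AMS Colloquium Publications 28, 1942.
\bibitem{why2} G. T. Whyburn, On $n$-arc connectedness, Trans. Amer. Math. Soc. 63 (1948).
\bibitem{xie} X. Xie, Quasi-isometric rigidity of Fuchsian buildings, Topology 45 (2006).
\end{thebibliography}

\end{document}
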